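\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introthm}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\KS}{KS}

\title[Complete ordinary subvarieties of Siegel varieties]{Positivity, isogenies and complete ordinary subvarieties of Siegel varieties}
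\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\geq 3$ and let $\Ac_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ in characteristic $p$. We prove that a complete subvariety of $\Ac_g$ which meets the ordinary locus has codimension strictly larger than $g$. This is a characteristic $p$ version of a theorem of Keel and Sadun, and it settles the ordinary case of their question on complete subvarieties of codimension $g$. The proof rests on a positivity result for the Hodge line bundles of $p$-power isogenous families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General picture}
Fix a prime $p$. We ask how large a complete subvariety of $\Ac_g$ can be in characteristic $p$ when its general point is ordinary. Over $\C$, such questions are governed by the curvature of the Hodge bundle, which turns the vanishing of a Chern class into a condition on tangent spaces. We show that for ordinary abelian varieties, isogenies of $p$-power degree can play this role.

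\subsection{History and motivation}
\subsubsection*{Complete subvarieties over the complex numbers}
Van der Geer \cite{vdG} proved that in any characteristic, a complete subvariety of $\Ac_g$ has codimension at least $g$. Oort conjectured that this bound is not attained in characteristic zero when $g\geq 3$, and Keel and Sadun proved his conjecture.

\begin{theorem*}[{\cite[Corollary 1.2]{KS}}]
If $g\geq 3$, then $\Ac_g\otimes\C$ has no complete subvariety of codimension $g$.
\end{theorem*}

Their main step determines the tangent spaces of such a subvariety. This step had also been obtained by Izadi \cite{Iz}, with a method of Colombo and Pirola \cite{CP}. More recently, Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} used the Ax--Schanuel theorem to find the exact maximal dimension over $\C$. All these proofs are transcendental.

\subsubsection*{Complete subvarieties in characteristic $p$}
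The theorem above is false in characteristic $p$, since the locus of abelian varieties of $p$-rank zero is complete \cite{Oo74} and has codimension $g$ \cite{Ko}. Keel and Sadun raise the following question, which we state for $g\geq 3$.

\begin{question*}[{\cite[Question 7.2]{KS}}]
Is the $p$-rank zero locus the only complete subvariety of codimension $g$ of $\Ac_g$ in characteristic $p$?
\end{question*}

The case closest to the complex one is that of subvarieties which meet the ordinary locus. To our knowledge, van der Geer's bound is the best published bound that applies to all of them.

\subsection{Our main result}
Subvarieties are irreducible. We call a subvariety \emph{ordinary} if it meets the ordinary locus.

\begin{introthm}[Theorem \ref{th_main}]
Let $g\geq 3$. Over an algebraically closed field of any characteristic $p>0$, every complete ordinary subvariety of $\Ac_g$ has codimension at least $g+1$.
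\end{introthm}

\begin{remark*}\
\begin{enumerate}
\item There is no assumption on the singularities or the monodromy of the subvariety, or on the way it meets the non-ordinary locus.
\item The statement fails for $g\leq 2$ and the bound is sharp for $g=3$. Indeed, a general complete intersection of dimension $g-1$ in the minimal compactification is ordinary and avoids the boundary.
\item We answer only the ordinary case of the question. Subvarieties contained in the non-ordinary locus are not treated here.
\end{enumerate}
\end{remark*}

\subsection{Positivity along an isogeny class}
Let $Z$ be a complete ordinary subvariety of dimension $e$ and let $\Lambda\simeq\Z_p^g$ be the Tate module of its geometric generic fibre. Each lattice in $\Lambda[1/p]$ defines an isogenous principally polarized abelian scheme over an alteration of $Z$. Its \emph{volume} is the top self-intersection of its Hodge line bundle, divided by the degree of the alteration. For the lattices $p^{-n}\Lambda$, the volume decreases like $p^{-2ne}$. We show that $\Lambda$ can be enlarged in one direction at a bounded cost.

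\begin{introthm}[Theorem \ref{th_pos}]
Every non-zero class in $\Lambda/p\Lambda$ has a representative $v$ such that the volumes attached to the lattices $\Lambda+p^{-n}\Z_pv$ are bounded below by a positive constant.
\end{introthm}

The proof combines the vanishing of the top Chern class of the Hodge bundle with a local estimate for Hasse invariants. This estimate uses growth rates of unit-root vectors, an idea which goes back to Dwork and Sperber \cite{DS} and was developed by Kramer-Miller \cite{KM}. For the variation of heights in an isogeny class over a curve, see \cite{GLP}.

\subsection{Elliptic factors and the Kodaira--Spencer map}
An element $v\in\Lambda$ defines a vector $\omega_v$ in the generic fibre of the Hodge bundle $\Omega$. Write $\KS:\Sym^2\Omega\to\Omega^1_Z$ for the Kodaira--Spencer map.

\begin{introthm}[Theorem \ref{th_deg}]
If $Z$ is complete, ordinary and of codimension $g$, then for every $v\in\Lambda$ the map $w\mapsto\KS(\omega_vw)$ has rank at most $g-1$.
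\end{introthm}

As in \cite{CP,Iz,GMST}, the contradiction comes from a non-constant elliptic isogeny factor, which a complete family cannot have. To find one, we intersect with the locus of products of elliptic curves. The difficulty, familiar from \cite{MST}, is that the whole intersection could be supported at supersingular points. Chai and Oort \cite{CO} and Asvin, He and Shankar \cite{AHS} overcame this for curves on modular surfaces by using $p$-power isogenies, and we follow the same principle. Theorem 2 provides isogenous families whose intersection numbers grow like $p^{nd}$, where $d=\dim Z$. If Theorem 3 failed, Newton's method would bound these numbers by a multiple of $p^{n(d-1)}$.

\subsection{Serre--Tate coordinates}
Theorem 3 involves only finitely many vectors $\omega_v$, but it applies to all the $p$-power Hecke translates of $Z$. This is enough to determine a formal germ.

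\begin{introthm}[Theorem \ref{th_lin}]
Let $g\geq3$. If there is a complete ordinary subvariety of codimension $g$, then there is one which is defined at some ordinary point by the equations $q(u,\cdot)=1$, where $q$ is the Serre--Tate pairing and $u$ is a primitive vector of the Tate module.
\end{introthm}

Theorems of de Jong \cite{dJ} and D'Addezio \cite{DA} then show that such a subvariety does not exist.

\subsection{Organization of the paper}
Section \ref{s_rec} collects what we need about ordinary abelian schemes. Section \ref{s_rank} contains a lemma on rank functions, which is used twice. In section \ref{s_loc} we estimate Hasse invariants along an isogeny class, and in section \ref{s_pos} we deduce Theorem 2. Theorem 3 is proved in section \ref{s_ell}, and Theorems 4 and 1 in section \ref{s_end}.

\section{Recollection on ordinary abelian schemes}\label{s_rec}

\subsection{The Hodge bundle}
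Let $k=\overline{\mathbb F}_p$, let $g\geq 2$ and put $d=g(g-1)/2$. Fix $N\geq3$ prime to $p$. We write $\Sh=\Ac_{g,N}$ for the Siegel variety over $k$ with symplectic level $N$ structure and $A$ for the universal abelian scheme. For an abelian scheme $B$, we write $B^t$ for its dual, $\Omega_B$ for its Hodge bundle and $\lambda_B$ for $\det\Omega_B$ or its first Chern class. Put $\lambda=\lambda_A$. The variety $\Sh$ is smooth of dimension $d+g$, and $\KS:\Sym^2\Omega_A\to\Omega^1_{\Sh}$ is an isomorphism.

\begin{proposition}\label{p_known}
Let $B$ be an abelian scheme of relative dimension $g$ over a projective variety.
\begin{enumerate}
\item The line bundle $\lambda_B$ is nef, and $\lambda$ is ample on $\Sh$.
\item The class $c_g(\Omega_B)$ is numerically trivial.
\item A complete subvariety of $\Ac_{h,N}$ has dimension at most $h(h-1)/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
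See \cite[V.2]{FC} for (1) and \cite{vdG} for (2) and (3). The proof of (2) needs no principal polarization. After an alteration the base is smooth, and Grothendieck--Riemann--Roch for $\Oc_{B^t}$ gives $c_g(\Omega_B)\,\mathrm{td}(\Omega_B)^{-1}=0$.
\end{proof}

Let $B$ be a generically ordinary abelian scheme over an integral scheme of characteristic $p$. Its \emph{Hasse divisor} $D_B$ is the divisor of the determinant of the map $\Omega_B\to\Omega_B^{(p)}$ induced by the Verschiebung. It is effective of class $(p-1)\lambda_B$, and $D_{B^{(p)}}=pD_B$.

\begin{lemma}\label{l_hasse}
We have $D_{B^t}=D_B$. If $f:B\to B'$ is a generically \'etale isogeny, then $D_B\geq D_{B'}$.
\end{lemma}
\begin{proof}
Let $\mathcal C\subset H^1_{\mathrm{dR}}(B)$ be the conjugate filtration. Then $D_B$ is the divisor of $\det(\Omega_B\to H^1_{\mathrm{dR}}/\mathcal C)$ and $D_{B^t}$ is that of $\det(\mathcal C\to H^1_{\mathrm{dR}}/\Omega_B)$. Both equal the divisor of $\det(\Omega_B\oplus\mathcal C\to H^1_{\mathrm{dR}})$. Since $f^*:\Omega_{B'}\to\Omega_B$ commutes with the Verschiebung, $D_B-D_{B'}$ is $p-1$ times the divisor of $\det f^*$.
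\end{proof}

\subsection{Tate modules}
Let $B$ be an ordinary abelian variety over an algebraically closed field $C$ and put $T(B)=\varprojlim B[p^n](C)$. Then
\[
B[p^\infty]=\bigl(T(B)\otimes\Q_p/\Z_p\bigr)\times\Hom\bigl(T(B^t),\mu_{p^\infty}\bigr).
\]
An element $v\in T(B)$ gives a point of $B[p]$, hence a character of $B^t[p]$. We write $\omega_v\in\Omega_{B^t}$ for the pullback of $dt/t$ by this character. This defines an isomorphism $T(B)\otimes C\simeq\Omega_{B^t}$, and $(f^t)^*\omega_v=\omega_{f(v)}$ for any homomorphism $f$. Suppose $B$ comes from an abelian scheme over a normal variety $S$ and the point of $B[p]$ is rational over $k(S)$. Then this point extends over $S$, so $\omega_v$ is a regular section.

Assume now that $B$ is principally polarized and identify $T(B)=T(B^t)$. For two lattices $\Lambda_1,\Lambda_2$ in $T(B)[1/p]$, there is a unique abelian variety $B(\Lambda_1,\Lambda_2)$ with a $p$-power quasi-isogeny to $B$ such that its Tate module is $\Lambda_1$ and that of its dual is $\Lambda_2$. The following facts are read off from the $p$-divisible groups.
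\begin{enumerate}
\item The quasi-isogeny $B(\Lambda_1,\Lambda_2)\to B(\Lambda_1',\Lambda_2')$ is an isogeny if $\Lambda_1\subset\Lambda_1'$ and $\Lambda_2\supset\Lambda_2'$. It is \'etale if moreover $\Lambda_2=\Lambda_2'$.
\item The dual of $B(\Lambda_1,\Lambda_2)$ is $B(\Lambda_2,\Lambda_1)$, and its Frobenius twist is $B(p\Lambda_1,\Lambda_2)$.
\item The varieties $B(p^n\Lambda_1,\Lambda_1)$ are principally polarized.
\end{enumerate}

\subsection{Complete families}\label{ss_models}
Let $Z\subset\Sh$ be a complete subvariety with function field $K$.

\begin{lemma}\label{l_isog}
Let $B$ be a principally polarized abelian variety with level structure over an algebraically closed field $C\supset K$. Let $Z_B\subset\Ac_{\dim B,N}$ be the closure of its moduli point.
\begin{enumerate}
\item If $B$ is an isogeny factor of $A_C$, then $Z_B$ is complete.
\item If $Z$ is ordinary and $B$ is isogenous to $A_C$, then $\dim Z_B=\dim Z$.
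\end{enumerate}
\end{lemma}
\begin{proof}
Descend the data to a finitely generated extension $K'$ of $K$. By the valuative criterion, $Z_B$ is complete if and only if $B$ has good reduction at all discrete valuations of $K'/k$. Good reduction passes to isogeny factors, which gives (1).

The dimension of $Z_B$ is the least transcendence degree over $k$ of an algebraically closed field of definition of $B$. An ordinary abelian variety acquires no new finite subgroup scheme under an extension of algebraically closed fields. This degree is therefore invariant under isogeny, which gives (2).
\end{proof}

A \emph{model} is a normal projective variety $S$ with a generically finite surjection $S\to Z$ and a $K$-embedding $k(S)\subset\overline K$. Every abelian variety isogenous to $A_{\overline K}$ extends to an abelian scheme over some model, because the finite flat subgroup schemes of $A$ of a given order are parametrized by a projective $Z$-scheme. Homomorphisms extend as well \cite[I.2.7]{FC}.

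We compare Cartier divisors after pulling them back to a common model $S$, and we divide intersection numbers by $[k(S):K]$. We will often use \emph{monotonicity}: if $D\leq D'$ are nef divisors, then replacing $D$ by $D'$ does not decrease an intersection number of nef divisors.

Assume that $Z$ is ordinary and put $\Lambda=T(A_{\overline K})$ and $U=\Lambda[1/p]$. We write $D(\Lambda_1,\Lambda_2)$ for the Hasse divisor of $A(\Lambda_1,\Lambda_2)$ on a model. It is effective and nef. By lemma \ref{l_hasse}, it decreases when either lattice is enlarged. Moreover $D(p\Lambda_1,\Lambda_2)=pD(\Lambda_1,\Lambda_2)$.

\section{Rank functions on a symmetric square}\label{s_rank}

In this section, $U$ is any $\Q_p$-vector space of dimension $g\geq1$. For subspaces $H,H'$ of $U$, we write $HH'\subset\Sym^2U$ for the span of the products $xy$ with $x\in H$ and $y\in H'$. In this notation a vector stands for the line it spans.

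\begin{definition}
A rank function on $U$ assigns an integer $r(P)$ to each subspace $P\subset\Sym^2U$ spanned by products. We require that $r(0)=0$, that $r$ is non-decreasing, and that
\begin{equation}\label{e_sub}
r(P+P')+r(P'')\leq r(P)+r(P')\qquad\text{whenever }P''\subset P\cap P'.
\end{equation}
\end{definition}

The induction in the next proof adapts the argument of \cite[Lemma 4.7]{KS} for spaces of symmetric matrices.

\begin{lemma}\label{l_rank}
Assume that $r(xU)\leq g-1$ for all $x\in U$. Then the hyperplanes $H\subset U$ such that $r(H^2)=r(U^2)$ are dense for the $p$-adic topology.
\end{lemma}
\begin{proof}
We use induction on $g$. If $r(U^2)=0$, and in particular if $g=1$, there is nothing to prove. Otherwise, the squares of rank zero span a subspace of rank zero, hence a proper subspace of $\Sym^2U$. So $r(x^2)\geq1$ for all $x$ outside a quadric. It suffices to fix such an $x$ and to prove density among the hyperplanes which contain $x$.

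Put $\overline U=U/x$. The kernel of $\Sym^2U\to\Sym^2\overline U$ is $xU$, and $\bar r(P/xU)=r(P)-r(xU)$ defines a rank function on $\overline U$. For $y\in U$, the products $xy$ and $x(x+y)$ cannot both have rank zero. Hence each $\bar y\in\overline U$ has a lift $y$ with $r(xy)\geq1$, and
\[
\bar r(\bar y\overline U)=r(xU+yU)-r(xU)\leq r(yU)-r(xy)\leq g-2.
\]
By induction, $r(H^2+xU)=r(U^2)$ for a dense set of hyperplanes $H\ni x$.

Call $H\ni x$ \emph{bad} if $r(xH)<r(xU)$. Suppose that $H_1,\dots,H_{g-1}$ are bad and have independent equations. Put $U_0=U$ and $U_i=H_1\cap\dots\cap H_i$. Since $U_{i-1}+H_i=U$, inequality \eqref{e_sub} gives
\[
r(xU_{i-1})-r(xU_i)\geq r(xU)-r(xH_i)\geq1.
\]
As $U_{g-1}=\Q_px$, we get $r(xU)\geq g$, which is excluded. So the equations of the bad hyperplanes lie in a proper subspace of $\overline U^\vee$, and we may discard these hyperplanes. If $H$ is not bad, then
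\[
r(H^2+xU)\leq r(H^2)+r(xU)-r(xH)=r(H^2).\qedhere
\]
\end{proof}

\section{Hasse invariants along an isogeny class}\label{s_loc}

Let $C$ be an algebraically closed field of characteristic $p$ with a real valuation $\nu$ and valuation ring $O$. In this section, $A$ is a principally polarized abelian scheme of relative dimension $g$ over $O$ with ordinary generic fibre, and $U=T(A_C)[1/p]$. The varieties $A(\Lambda_1,\Lambda_2)$ and their quasi-isogenies extend over $O$. We write $h(\Lambda_1,\Lambda_2)$ for the valuation of the Hasse invariant.

\begin{proposition}\label{p_norm}
There is a function $\rho:\Sym^2U^\vee\to\R_{\geq0}$ with $\rho(s+s')\leq\max(\rho(s),\rho(s'))$ and $\rho(as)=|a|_p\,\rho(s)$ for $a\in\Q_p$, such that for all lattices $\Lambda_1,\Lambda_2\subset U$,
\[
\frac{h(\Lambda_1,\Lambda_2)}{g(p-1)}\ \leq\ \max_{\phi\in\Lambda_1^\vee,\ \psi\in\Lambda_2^\vee}\rho(\phi\psi)\ \leq\ 8\,h(\Lambda_1,\Lambda_2).
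\]
\end{proposition}

We begin with some notation. For $x=\sum p^i[x_i]\in W(C)$, put
\[
w_n(x)=\max(0,-\nu(x_0),\dots,-\nu(x_n)),\qquad \|x\|=\limsup_n p^{-n}w_n(x),
\]
and $w_{-1}=0$. For $a\in O$, we have $w_n(x)\leq\nu(a)$ if and only if $[a]x\in W(O)+p^{n+1}W(C)$. With $\sigma$ the Frobenius, this gives
\begin{gather*}
w_n(x+y)\leq\max(w_n(x),w_n(y)),\qquad w_n(xy)\leq w_n(x)+w_n(y),\\
w_n(\sigma x)=pw_n(x),\qquad w_n(px)=w_{n-1}(x).
\end{gather*}
In particular $\|px\|=\|x\|/p$, so $\|\cdot\|$ extends to $W(C)[1/p]$. For vectors and matrices we take the maximum over the entries.

Let $\mathcal R\subset W(C)$ be the subring of those $x$ for which $w_n(x)$ is bounded by a polynomial in $n$. An element of $\mathcal R$ which is non-zero modulo $p$ has the form $[a](1-pz)$ with $z\in\mathcal R$. It is invertible in $\mathcal R$ because $w_n((1-pz)^{-1})\leq nw_n(z)$. So $\mathcal R$ is a discrete valuation ring with completion $W(C)$. The function $\|\cdot\|$ vanishes on the field $\mathcal K=\mathcal R[1/p]$, and $\|ax\|\leq\|x\|$ for $a\in\mathcal R$.

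\begin{lemma}\label{l_growth}
Let $B$ be a generically ordinary abelian scheme of relative dimension $g$ over $O$, with Hasse invariant of valuation $h$. Let $(M,\mathsf F,\mathsf V)$ be its contravariant Dieudonn\'e module over $W(O)$ \cite{BBM}. Compute $w_n$ on $M\otimes W(C)$ in a basis of $M$.
\begin{enumerate}
\item Every $y\in M\otimes W(C)$ with $\mathsf Vy=y$ lies in $M$.
\item If $x_1,\dots,x_g$ is a $\Z_p$-basis of the vectors fixed by $\mathsf F$, then
\[
\frac h{g(p-1)}\leq\max_i\|x_i\|\leq 8h.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\mathsf V$ is $\sigma^{-1}$-linear and preserves $M$, we have $w_n(\mathsf Vy)\leq w_n(y)/p$. This proves (1). If $\mathsf Fx=x$, then $\mathsf Vx=px$, so $w_n(x)\geq pw_{n-1}(x)$ and $\|x\|\geq w_0(x)$.

Choose a basis of $M$ whose last $g$ vectors lift a basis of $\Omega_B\subset M/pM$. With $x=(x',x'')$, the equation $\mathsf Fx=x$ reads
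\[
x'=\alpha\,\sigma x'+p\beta\,\sigma x'',\qquad x''=\gamma\,\sigma x'+p\delta\,\sigma x''.
\]
The four matrices have entries in $W(O)$, and the reduction $\bar\alpha$ is the Hasse--Witt matrix, so $\nu(\det\bar\alpha)=h$. The reductions of the $x_i'$ form an invertible matrix $X$ over $C$ with $X=\bar\alpha X^{(p)}$. Hence $\nu(\det X)=-h/(p-1)$, and some entry of $X$ has valuation at most $-h/(g(p-1))$. This is the lower bound.

Write $\det\alpha=[a](1-p[a]^{-1}z)$ with $\nu(a)=h$ and $z\in W(O)$. We see that $w_n(\alpha^{-1})\leq(n+1)h$. Put $b_n=p\max(w_n(x'),w_{n-1}(x''))$ and $b_{-1}=0$. The second equation gives $w_n(x)\leq b_n$. The first one, solved for $\sigma x'$, gives
\[
b_n\leq(n+1)h+\max(b_n/p,\ pb_{n-1}).
\]
Therefore $b_n\leq2(n+1)h+pb_{n-1}$, and $p^{-n}b_n\leq2h\sum_{j\geq0}(j+1)p^{-j}\leq8h$.
\end{proof}

\begin{proof}[Proof of proposition \ref{p_norm}]
Let $M$ be the Dieudonn\'e module of $A(\Lambda_1,\Lambda_2)$. We have
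\[
M\otimes W(C)=(\Lambda_1^\vee\oplus\Lambda_2)\otimes W(C),
\]
where $\Lambda_1^\vee$ is fixed by $\mathsf F$ and $\Lambda_2$ is fixed by $\mathsf V$. The $\mathcal K$-vector space $\mathcal M=M\otimes\mathcal K$ does not depend on the lattices. The polarization of $A$ gives it a $\mathcal K$-valued symplectic form, which is the standard form of $U^\vee\oplus U$ up to sign.

By lemma \ref{l_growth}(1), $\mathcal M$ contains the Lagrangian $U\otimes\mathcal K$, and the form identifies the quotient with $U^\vee\otimes\mathcal K$. Choose a Lagrangian complement. It is spanned by vectors $\phi+\xi(\phi)$ with $\phi\in U^\vee$, where $\xi:U^\vee\to U\otimes W(C)[1/p]$ is $\Q_p$-linear. Isotropy means that $\psi(\xi(\phi))$ is symmetric in $\phi$ and $\psi$. We obtain a linear map $\Sym^2U^\vee\to W(C)[1/p]$, and we let $\rho$ be its composite with $\|\cdot\|$.

The submodule $\Lambda_2\otimes\mathcal R$ of $M\otimes\mathcal R$ is a direct summand with quotient $\Lambda_1^\vee\otimes\mathcal R$, as one checks after completion. Let $(\phi_i)$ and $(\psi_j)$ be bases of $\Lambda_1^\vee$ and $\Lambda_2^\vee$. Then $M\otimes\mathcal R$ has a basis formed by the basis of $\Lambda_2$ dual to $(\psi_j)$ and by vectors $\phi_i+\xi_i$, where $\xi_i-\xi(\phi_i)\in U\otimes\mathcal K$. In this basis, the coordinates of $\phi_i$ are $0$, $1$ and the $-\psi_j(\xi_i)$. A change of basis over $\mathcal R$ does not affect $\|\cdot\|$, so
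\[
\|\phi_i\|=\max_j\rho(\phi_i\psi_j).
\]
Lemma \ref{l_growth}(2) now gives both inequalities, and shows that $\rho$ is finite.
\end{proof}

\section{Positivity of the Hodge line bundle}\label{s_pos}

Let $Z\subset\Sh$ be a complete ordinary subvariety of dimension $e$. We use the notation of section \ref{ss_models}. For $\phi\in\Lambda^\vee$, consider the increasing sequence of lattices
\[
\Lambda_{\phi,n}=\{x\in p^{-n}\Lambda\mid\phi(x)\in\Z_p\},\qquad \Lambda_{\phi,n}^\vee=p^n\Lambda^\vee+\Z_p\phi.
\]

\begin{proposition}\label{p_chern}
If $e\geq g$ and $\phi$ is primitive, then $D(\Lambda_{\phi,n},\Lambda)^g\cdot\lambda^{e-g}$ tends to $0$.
\end{proposition}
\begin{proof}
Put $B_n=A(p^n\Lambda_{\phi,n},\Lambda)$ and $\mu_n=p^{-n}\lambda_{B_n}$. Then $(p-1)\mu_n$ is the class of $D(\Lambda_{\phi,n},\Lambda)$. By monotonicity, the numbers $\mu_{n_1}\cdots\mu_{n_g}\lambda^{e-g}$ are bounded, and they have a limit $I$ when all the $n_i$ tend to infinity. We must show that $I=0$.

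There is a generically \'etale isogeny $B_j\to B_{j-1}$ of degree $p$. By \cite{TO}, its kernel is the zero scheme, in the total space of a line bundle $\mathcal L_j$, of a section of $\mathcal L_j^p$. Computing its co-Lie complex in two ways, we get in $K$-theory
\[
[\Omega_{B_j}]-[\Omega_{B_{j-1}}]=[\mathcal L_j^{-1}]-[\mathcal L_j^{-p}].
\]
In particular $c_1(\mathcal L_j)=p^{j-1}\tau_j$, where $\tau_j=(p\mu_j-\mu_{j-1})/(p-1)$. It follows that $p^{-ng}c_g(\Omega_{B_n})$ is the part of degree $g$ of
\begin{equation}\label{e_chern}
\Bigl(\sum_ap^{-na}c_a(\Omega_A)\Bigr)\prod_{i=0}^{n-1}\frac{1-p^{-i-1}\tau_{n-i}}{1-p^{-i}\tau_{n-i}}.
\end{equation}
Its product with $\lambda^{e-g}$ is zero by proposition \ref{p_known}(2).

Each factor of the product in \eqref{e_chern} is a power series with non-negative coefficients, and
\[
\prod_{i\geq0}\frac{1-p^{-i-1}t}{1-p^{-i}t}=\frac1{1-t}.
\]
So in each degree, the coefficients of the infinite product add up to $1$. The numbers $\tau_{n-i_1}\cdots\tau_{n-i_g}\lambda^{e-g}$ are bounded, and they tend to $I$ for fixed $i_1,\dots,i_g$. By dominated convergence, the contribution of $a=0$ tends to $I$.

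The numbers $c_a(\Omega_A)\mu_{n_1}\cdots\mu_{n_{g-a}}\lambda^{e-g}$ are bounded too. To see this, compute them on the flag bundle of $\Omega_A$, write each Chern root as a difference of ample classes and use monotonicity. The contribution of $a\geq1$ is therefore $O(p^{-n})$, and $I=0$.
\end{proof}

\begin{theorem}\label{th_pos}
Every non-zero class in $\Lambda/p\Lambda$ has a representative $v\in\Lambda$ such that the lattices $\Lambda_n=\Lambda+p^{-n}\Z_pv$ satisfy
\[
\inf_n\ D(\Lambda_n,\Lambda_n)^e>0.
\]
\end{theorem}
\begin{proof}
Put $D=D(\Lambda,\Lambda)$. For a pair $s=(\phi,\psi)$ of elements of $\Lambda^\vee$, put $D_{s,n}=D(\Lambda_{\phi,n},\Lambda_{\psi,n})$. These divisors are at most $D$ and decrease with $n$. For a finite set $\Sigma$ of pairs, put $D_{\Sigma,n}=\sum_{s\in\Sigma}D_{s,n}$ and
\[
r(\Sigma)=\max\bigl\{0\leq j\leq e\ \big|\ \lim_nD_{\Sigma,n}^j\cdot D^{e-j}>0\bigr\}.
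\]
We claim that this defines a rank function on $U^\vee$.

First, $r$ is submodular. Fix a finite set $\Sigma_0$ of pairs. The polynomials $(t_0D+\sum_{s\in\Sigma_0}t_sD_{s,n})^e$ converge to a non-zero polynomial. The volume polynomial of nef divisors on a projective variety is Lorentzian \cite[Theorem 4.6]{BH}. A limit of Lorentzian polynomials is Lorentzian, so the support $J$ of our limit is M-convex \cite[Theorem 2.25]{BH}. By monotonicity, $r(\Sigma)=\max_{\alpha\in J}\sum_{s\in\Sigma}\alpha_s$ for $\Sigma\subset\Sigma_0$. For an M-convex set $J$, this function of $\Sigma$ is submodular \cite[Chapter 4]{Mu}.

Next, let $s=(\phi,\psi)$ be such that $\phi\psi$ lies in the span of the products attached to $\Sigma$. We apply proposition \ref{p_norm} to an extension to $\overline K$ of the valuation of each prime divisor of a model. It bounds the multiplicity of $D_{s,n}$ by $g(p-1)\max(\rho(\phi\psi),8p^{-n}h(\Lambda,\Lambda))$. It also bounds $\rho(\phi\psi)$ by a fixed multiple of the multiplicity of $D_{\Sigma,n}$. Hence
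\[
D_{s,n}\leq c\,(D_{\Sigma,n}+p^{-n}D)
\]
with $c$ independent of $n$, and $r(\Sigma\cup\{s\})=r(\Sigma)$. So $r(\Sigma)$ depends only on the span of the products, and the claim follows.

If $\Sigma$ consists of all pairs from a basis of $\Lambda^\vee$, proposition \ref{p_norm} gives $D\leq8g(p-1)D_{\Sigma,n}$. Thus $r(\Sym^2U^\vee)=e$. Since $D_{(\phi,\psi),n}\leq D(\Lambda_{\phi,n},\Lambda)$, proposition \ref{p_chern} gives $r(\phi U^\vee)\leq g-1$ for all $\phi$. This bound is trivial if $e<g$.

By lemma \ref{l_rank}, the given class has a representative $v$ such that $H=v^\perp$ satisfies $r(H^2)=e$. Let $\Sigma$ consist of all pairs from a basis of $H\cap\Lambda^\vee$. For $\phi$ in this basis we have $\Lambda_n\subset\Lambda_{\phi,n}$. So $D_{\Sigma,n}\leq|\Sigma|\,D(\Lambda_n,\Lambda_n)$, and we conclude by monotonicity.
\end{proof}

\section{Products of elliptic curves}\label{s_ell}

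Consider the product map $Y=\Ac_{1,N}^g\to\Sh$. It is proper by the valuative criterion. It is a monomorphism, because the automorphisms which act by $\pm1$ on the factors are determined by their action on the $N$-torsion. So $Y$ is a smooth closed subvariety of codimension $d$. It is affine, and therefore meets any complete subvariety in a finite set.

\subsection{A lower bound}
The limit of Hecke translates computed below is an instance of the pull-push forms studied by Tayou and Tholozan \cite{TT}.

\begin{proposition}\label{p_hecke}
There is a constant $c_0>0$ with the following property. Let $S$ be a normal projective variety of dimension $d$ and $\pi:S\to\Sh$ a morphism. Then there are a connected finite \'etale cover $S'\to S$ and a morphism $\pi':S'\to\Sh$ such that $\pi'^*A$ is prime-to-$p$ isogenous to $(\pi^*A)_{S'}$ and
\[
\deg\pi'^*[Y]\geq c_0\deg\pi'^*\lambda^d.
\]
\end{proposition}
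\begin{proof}
Fix a prime $\ell\neq p$ with $\ell\equiv1\bmod N$. Consider the Hecke correspondence of $\mathrm{diag}(\ell^mI_g,\ell^{-m}I_g)$. Its projections $p_1,p_2$ are finite \'etale, also over $W(k)$, and their degree $\delta_m$ tends to infinity. Put $y_m=\delta_m^{-1}p_{1*}p_2^*[Y]$.

We first work over $\C$, where the Siegel variety is $\Gamma\backslash G/\mathrm U(g)$ with $G=\mathrm{Sp}_{2g}(\R)$. We claim that $y_m$ tends to $b\lambda^d$ in real cohomology, for some $b\neq0$. Let $\eta$ be a closed $2g$-form with compact support. Let $\tau$ be the unit $2g$-vector tangent to $Y$ at the base point, and put $f(x)=\eta(x_*\tau)$ for $x\in\Gamma\backslash G$. Then $\langle y_m,\eta\rangle$ is the integral of a normalized Hecke translate of $f$ over the orbit of $\mathrm{SL}_2(\R)^g$ above $Y$, which has finite volume.

These translates are uniformly bounded. Since $f$ is continuous with compact support, they converge pointwise to the mean of $f$ \cite[Theorem 1.6]{COU}. So $\langle y_m,\eta\rangle$ tends to $\int\eta\wedge\theta$, where $\theta$ is the invariant $2d$-form defined at the base point, up to a positive factor, by
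\[
\alpha\wedge\theta=\Bigl(\int_{\mathrm U(g)}\alpha(\kappa_*\tau)\,d\kappa\Bigr)\mathrm{vol}\qquad\text{for all $2g$-covectors }\alpha.
\]
The algebra of invariant forms is the cohomology of the Lagrangian Grassmannian. It is generated by the Chern forms $c_i$ of $\Omega_A$, we have $c_g^2=0$, and its quotient by $c_g$ is spanned in degree $2d$ by $c_1^d$ (see \cite{vdG}). Write $\theta=bc_1^d+c_g\wedge\theta'$. On $Y$, the form $c_g$ is the product of the Chern forms of the $g$ modular curves. Hence $c_g\wedge\theta\neq0$, and $b\neq0$. As $c_g$ is exact on the Siegel variety, the claim follows.

Over $W(k)$, the Siegel variety has a smooth compactification whose boundary is a relative normal crossing divisor \cite{FC}. Its geometric fibres therefore have the same $\ell$-adic cohomology, and every $\Q$-linear relation between $\lambda^d$ and the $y_m$ over $\C$ also holds over $k$. So $\deg\pi^*$ is a well-defined linear form, with rational values, on their $\Q$-span in Betti cohomology. This span has finite dimension, and we get
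\[
\deg\pi^*y_m\longrightarrow b\deg\pi^*\lambda^d.
\]
The left side is non-negative, since complete subvarieties meet $Y$ in finite sets. Put $c_0=|b|/2$. For $m$ large we have $\deg\pi^*y_m\geq c_0\deg\pi^*\lambda^d$. Since $p_1^*\lambda=p_2^*\lambda$, some connected component $S'$ of $S\times_{\Sh,p_1}(\text{correspondence})$, mapped to $\Sh$ by $p_2$, has the required property.
\end{proof}

\subsection{An upper bound}
Let $Z\subset\Sh$ be a complete ordinary subvariety of dimension $d$. We say that $v\in\Lambda$ is \emph{transverse} if the map
\[
\Omega_{A_{\overline K}}\longrightarrow\Omega^1_{K/k}\otimes_K\overline K,\qquad w\longmapsto\KS(\omega_vw)
\]
is injective. This depends only on $v$ modulo $p$.

Assume that $v$ is transverse. Choose sections $s_0,\dots,s_g$ of some power $\lambda^m$ on $\Sh$ such that $s_0|_Z\neq0$ and such that $s_1,\dots,s_g$ generate the ideal of $Z$ on $\{s_0\neq0\}$. Let $Z_1$ be a model, finite over $Z$, over which the $p$-torsion point $v$ is defined. On $Z_1$, the differentials $ds_1,\dots,ds_g$ and the map $w\mapsto\KS(\omega_vw)$ define a generically injective map of vector bundles
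\[
J:(\lambda^{-m})^{\oplus g}\oplus\Omega_A\longrightarrow\Omega^1_{\Sh}|_{Z_1}.
\]
Since $\lambda$ is ample on $Z_1$, some power $\lambda^{m_1}$ has a non-zero section which lies in the product of $(s_0)$ with the ideal of maximal minors of $J$. Let $\Delta$ be its divisor.

\begin{lemma}\label{l_newton}
Let $S$ be a model above $Z_1$ and $\pi:S\to\Sh$ a morphism. Put $B=\pi^*A$ and let $f:B\to A_S$ be an isogeny such that
\[
f(T(B))+p\Lambda=\Z_pv+p\Lambda.
\]
Assume that the points of $B[p](\overline K)$ are rational over $k(S)$. Then the order of the ideal $\pi^{-1}I_Y\cdot\Oc_S$ along any prime divisor of $S$ is at most twice the multiplicity of $\Delta$.
\end{lemma}
\begin{proof}
Let $O$ be the completed local ring of the prime divisor, $t$ a uniformizer and $z\in Z(O)$ the tautological point. Let $\delta$ be the multiplicity of $\Delta$ and put $n_0=2\delta+1$. Suppose that the lemma fails. Then $B$ is a product of elliptic curves $E_1\times\dots\times E_g$ modulo $t^{n_0}$.

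The image of $(f^t)^*:\Omega_{B^t}\to\Omega_{A^t}=\Omega_A$ over $O$ is free of rank one and contains $\omega_v$. Lift generators of the $\Omega_{E_i^t}$ to a basis of $\Omega_{B^t}$. One of these vectors, say the $i$-th, maps to a generator $w$ of the image. Let $\beta:E_i\to A_z$ be the restriction of $f$, defined modulo $t^{n_0}$. Then $(\beta^t)^*$ sends a generator of $\Omega_{E_i^t}$ to $w$.

Let $J_w$ be the map $J$ over $O$, with $w$ in place of $\omega_v$. Since $\omega_v\in Ow$, it has a maximal minor of valuation at most $\delta$. So the cokernel of its transpose
\[
J_w^\vee:T_z\Sh\longrightarrow O^g\oplus\Lie A_z
\]
is killed by $t^\delta$. In particular $w$, and hence $\beta$, is non-zero modulo $t^{\delta+1}$.

Lift $E_i$ to an elliptic curve $E$ over $O$ with $j(E)\notin k$. Starting from $(z,\beta)$, we construct for $n\geq n_0$ a point $z_n\in\Sh(O)$ and a homomorphism $\beta_n:E\to A_{z_n}$ modulo $t^n$ such that
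\[
s_1(z_n)\equiv\dots\equiv s_g(z_n)\equiv0\bmod t^n,\qquad (z_{n+1},\beta_{n+1})\equiv(z_n,\beta_n)\bmod t^{n-\delta}.
\]
Suppose that $(z_n,\beta_n)$ is given. It agrees with $(z,\beta)$ modulo $t^{\delta+1}$. The ideal $I=t^{n-\delta}O/t^{n+1}O$ has square zero and is killed by $t^{\delta+1}$. The lifts $z'\in\Sh(O/t^{n+1})$ of $z_n\bmod t^{n-\delta}$ form a torsor under $T_z\Sh\otimes I$. The obstruction $o(z')$ to lifting $\beta_n\bmod t^{n-\delta}$ to a homomorphism $E\to A_{z'}$ lies in
\[
H^1(E,\Oc_E)\otimes\Lie A_z\otimes I\simeq\Lie A_z\otimes I.
\]
When $z'$ is moved by a tangent vector, $o(z')$ changes by the image under $\beta^*$ of the Kodaira--Spencer class of that vector. Hence $z'\mapsto(s_1(z'),\dots,s_g(z'),o(z'))$ is an affine map whose linear part is $J_w^\vee\otimes I$, up to signs. Its value at $z_n$ vanishes modulo $t^n$, so it lies in $(O^g\oplus\Lie A_z)\otimes t^\delta I$. This module is contained in the image of the linear part. The affine map therefore has a zero, which gives $(z_{n+1},\beta_{n+1})$.

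In the limit we obtain $z_\infty\in\Sh(O)$ and, by Grothendieck's existence theorem, a non-zero homomorphism $E\to A_{z_\infty}$. The sections $s_1,\dots,s_g$ vanish at $z_\infty$. The section $s_0$ does not, because $z_\infty\equiv z$ modulo $t^{\delta+1}$. So the closure of the image of $z_\infty$ is contained in $Z$, and it is complete. By lemma \ref{l_isog}(1), the moduli point of $E$ has complete closure in the affine curve $\Ac_{1,N}$. This contradicts $j(E)\notin k$.
\end{proof}

\begin{theorem}\label{th_deg}
If $Z\subset\Sh$ is a complete ordinary subvariety of dimension $d$, then no $v\in\Lambda$ is transverse.
\end{theorem}
\begin{proof}
Suppose that $v$ is transverse, so that $v\notin p\Lambda$. We may change $v$ modulo $p$ and assume that it satisfies theorem \ref{th_pos}. For $n\geq1$, the principally polarized abelian variety $A(p^n\Lambda_n,\Lambda_n)$ has Tate module $p^n\Lambda+\Z_pv$ and maps to $A$ by an isogeny. Its Hodge class is $p^n\mu_n$, where $(p-1)\mu_n$ is the class of $D(\Lambda_n,\Lambda_n)\leq D(\Lambda,\Lambda)$. We have $\mu_n^d\geq c>0$ for all $n$.

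We apply proposition \ref{p_hecke} to this family. A prime-to-$p$ isogeny changes neither the Hodge class nor the $p$-adic Tate module. After enlarging the model, we get $\pi:S\to\Sh$ as in lemma \ref{l_newton}, with $\pi^*\lambda=p^n\mu_n$ and
\begin{equation}\label{e_low}
\deg\pi^*[Y]\geq c_0\,c\,p^{nd}.
\end{equation}
Here degrees are divided by $[k(S):K]$. After a normalized blow-up, $\pi^{-1}Y$ is an effective Cartier divisor $\mathcal E$, and lemma \ref{l_newton} gives $\mathcal E\leq2\Delta$.

Fix $m_2$ such that $I_Y\otimes\lambda^{m_2}$ is globally generated on $\Sh$. The class $\mathcal L=m_2\pi^*\lambda-\mathcal E$ is nef. Since $\pi(\mathcal E)$ is finite, both $\pi^*\lambda$ and the pullback of the normal bundle of $Y$ are trivial on $\mathcal E$. By \cite[Proposition 6.1]{Fu},
\[
\deg\pi^*[Y]=\mathcal E\cdot(-\mathcal E)^{d-1}=\mathcal E\cdot\mathcal L^{d-1}.
\]
The divisor $\Delta$ is nef of class $m_1\lambda$, so monotonicity gives
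\[
\deg\pi^*[Y]\leq2\Delta\cdot\mathcal L^{d-1}\leq2m_1\lambda\cdot(m_2p^n\mu_n)^{d-1}\leq2m_1m_2^{d-1}\,(\lambda^d\cdot Z)\,p^{n(d-1)}.
\]
The integers $m_1$ and $m_2$ do not depend on $n$. This contradicts \eqref{e_low} for $n$ large.
\end{proof}

\section{Complete ordinary subvarieties of the Siegel variety}\label{s_end}

\subsection{Serre--Tate coordinates}
Let $Z\subset\Sh$ be a complete ordinary subvariety of dimension $d$ and let $x\in Z(k)$ be a smooth ordinary point. Let $(R,\mathfrak m)$ be the completed local ring of $Z$ at $x$ and $L$ its fraction field. We choose an embedding $\overline K\subset\overline L$, which identifies $\Lambda$ with $T(A_x)$.

By \cite[Theorem 2.1]{Ka}, the deformation $A_R$ corresponds to a $\Z_p$-linear map
\[
q:\Sym^2\Lambda\longrightarrow1+\mathfrak m,
\]
whose values generate $R$ topologically. By \cite[Theorem 3.7.1]{Ka}, we have $\KS(\omega_a\omega_b)=d\log q(ab)$. Taking $p$-power roots extends $q$ to $\Sym^2U$.

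For a lattice $\Lambda'\supset\Lambda$, the ring $R'=R[q(\Sym^2\Lambda')]$ is a complete local domain, and we write $L(\Lambda')$ for its fraction field. The restriction of $q$ to $\Sym^2\Lambda'$ defines a principally polarized deformation of $A_x(\Lambda',\Lambda')$ over $R'$. It is isogenous to $A_{R'}$, by the criterion for lifting homomorphisms in \cite[Theorem 2.1]{Ka}. By lemma \ref{l_isog}, the closure $Z(\Lambda')$ of its moduli point is again a complete ordinary subvariety of dimension $d$.

For a subspace $P\subset\Sym^2U$, put
\[
L_n(P)=L\bigl(q(s)^{1/p^n}\ \big|\ s\in P\cap\Sym^2\Lambda\bigr).
\]
Raising $L_{n+1}(P)/L_n(P)$ to the $p$-th power and taking the compositum with $L$ yields $L_n(P)/L_{n-1}(P)$. So the degrees $[L_{n+1}(P):L_n(P)]$ do not decrease with $n$. They are at most $p^{\dim P}$, and we write $p^{r(P)}$ for their final value. If $r(P)=\dim P$ and $(s_i)$ is a basis of $P\cap\Sym^2\Lambda$, then the $q(s_i)^{1/p^n}$ are $p$-independent in $L_n(P)$ for $n$ large.

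\begin{lemma}\label{l_insep}
The function $r$ is a rank function on $U$. We have $r(U^2)=d$, and $r(vU)\leq g-1$ for all $v\in U$.
\end{lemma}
\begin{proof}
We have $r(P)=\lim\frac1n\log_p[L_n(P):L]$, and this limit is unchanged if $P\cap\Sym^2\Lambda$ is replaced by a sublattice of finite index. So \eqref{e_sub} follows from
\[
[L_n(P)L_n(P'):L_n(P)]\leq[L_n(P'):L_n(P'')].
\]
Since the values of $q$ generate $R$, we have $L_n(U^2)=L^{1/p^n}$ and $r(U^2)=d$.

Suppose that $r(vU)=g$. We may assume that $v$ is part of a basis $v,v_2,\dots,v_g$ of $\Lambda$. For $n$ large, the elements $q(v^2)^{1/p^n}$ and $q(vv_j)^{1/p^n}$ are $p$-independent in $L_n(vU)$. Put $v'=p^{-n}v$ and $\Lambda'=\Lambda+\Z_pv'$. The field $L(\Lambda')$ is obtained from $L_n(vU)$ by adjoining a $p^n$-th root of the first of these elements. Counting degrees, we see that
\[
q(v'^2),\ q(v'v_2),\ \dots,\ q(v'v_g)
\]
are $p$-independent in $L(\Lambda')$. Their logarithmic differentials are then linearly independent. So $v'$ is transverse for $Z(\Lambda')$, which contradicts theorem \ref{th_deg}.
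\end{proof}

\begin{lemma}\label{l_coord}
After replacing $(Z,x)$ by another such pair, there is a decomposition $\Lambda=H_0\oplus\Z_pu$ such that $q$ identifies $\mathrm{Spf}\,R$ with the formal torus $\mathbb T=\Hom(\Sym^2H_0,\widehat{\mathbb G}_m)$.
\end{lemma}
\begin{proof}
By lemmas \ref{l_rank} and \ref{l_insep}, there is a hyperplane $H\subset U$ with $r(H^2)=d=\dim H^2$. For $n$ large, the degree $[L^{1/p^n}:L_n(H^2)]$ is a constant $p^c$, so $L^{1/p^{n-c}}\subset L_n(H^2)$. Put $\Lambda'=\Lambda+p^{-n}(H\cap\Lambda)$ with $n\geq c$ large. Then $L(\Lambda')=L_{2n}(H^2)$, and $q$ sends a basis of $\Sym^2(H\cap\Lambda')$ to $p$-independent elements of this field.

Thus, at the generic point of $Z(\Lambda')$, the forms $\KS(\omega_a\omega_b)$ span the cotangent space when $a$ and $b$ run over a certain hyperplane of $\Lambda'/p\Lambda'$. This is an open condition on the finite \'etale cover of the smooth ordinary locus which trivializes the Tate module modulo $p$. So it holds at some smooth ordinary closed point $x'$ of $Z(\Lambda')$. We take this pair, and we lift the hyperplane to a direct summand $H_0$ of $T(A_{x'})$. The map to $\mathbb T$ is then an isomorphism on tangent spaces, hence an isomorphism.
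\end{proof}

\begin{theorem}\label{th_lin}
Assume that $g\geq3$ and let $(Z,x)$ be as in lemma \ref{l_coord}. Then $u$ can be chosen so that $q(u\Lambda)=1$.
\end{theorem}
\begin{proof}
Put $H=H_0[1/p]$. For $\phi\in H_0^\vee$, let $\gamma_\phi$ be the cocharacter of $\mathbb T$ given by the bilinear form $\phi\otimes\phi$. These cocharacters generate the cocharacter lattice. We start with a claim.

\smallskip
$(*)$ \emph{Let $h\in H_0$ be primitive and let $s\in\Sym^2\Lambda$ satisfy $r(hH+\Q_ps)\leq g-1$. If $\phi(h)=0$, then the function $q(s)$ on $\mathbb T$ is invariant under translation by $\gamma_\phi$.}
\smallskip

To prove it, complete $h$ to a basis $(h_j)$ of $H_0$. The $g-1$ functions $t_j=q(hh_j)-1$ are part of a system of coordinates $(t,t')$ on $\mathbb T$. Hence $L_n(hH)$ has degree $p^{n(g-1)}$ over $L$. The field $L_n(hH+\Q_ps)$ has degree at most $p^{n(g-1)}$, so the two are equal. Therefore
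\[
q(s)\in R\cap L^{p^n}(t)=k[[t,t'^{\,p^n}]]
\]
for all $n$, and $q(s)\in k[[t]]$. The $t_j$ are invariant under $\gamma_\phi$, which proves $(*)$.

Put $F_h=q(hu)$ for $h\in H_0$. It depends $\Z_p$-linearly on $h$. By lemma \ref{l_insep} and $(*)$, it is invariant under $\gamma_\phi$ when $\phi(h)=0$. For $\phi,\psi\in H_0^\vee$, consider the power series
\[
\frac{F_h\bigl(y\,\gamma_\phi(a)\gamma_\psi(a')\bigr)\,F_h(y)}{F_h\bigl(y\,\gamma_\phi(a)\bigr)\,F_h\bigl(y\,\gamma_\psi(a')\bigr)},\qquad (y,a,a')\in\mathbb T\times\widehat{\mathbb G}_m^2.
\]
It is linear in $h$, with values in a torsion-free $\Z_p$-module, and it equals $1$ on $\ker\phi$ and on $\ker\psi$. So it equals $1$ for all $h$ when $\phi$ and $\psi$ are linearly independent. Such pairs are dense because $g-1\geq2$. By continuity, it equals $1$ for all $\phi$ and $\psi$. It follows that $F_h$ is a character of $\mathbb T$.

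Thus $F_h=q(b(h))$ for a linear map $b:H_0\to\Sym^2H_0$. View $b(h)$ as a quadratic form on $H^\vee$. The polynomial $b(h)(\phi)$ has bidegree $(1,2)$ and vanishes on the irreducible quadric $\phi(h)=0$. It is therefore equal to $\phi(h)\phi(h')$ for some $h'\in H$. So $b(h)=hh'$, and $h'\in H_0$ since $b$ is integral. Replacing $u$ by $u-h'$, we get $q(uH_0)=1$.

Finally, let $h\in H_0$ be primitive. We now have $L_n((u+h)U)=L_n(hH+\Q_pu^2)$, so $(*)$ applies to $s=u^2$. Every $\phi$ kills some primitive $h$, again because $g-1\geq2$. Hence $q(u^2)$ is invariant under $\mathbb T$, and it equals $1$.
\end{proof}

\subsection{End of the proof}
We use the following three results. Let $B$ be an abelian variety over a finitely generated extension $K_0$ of $\mathbb F_p$.
\begin{enumerate}
\item[(a)] The Galois representation $\bigl(\varprojlim B[p^n](\overline K_0)\bigr)[1/p]$ is semi-simple \cite[Theorem 1.1.2]{DA}.
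\item[(b)] The map $\End(B)\otimes\Z_p\to\End(B[p^\infty])$ is bijective \cite[Theorem 2.6]{dJ}.
\item[(c)] If $\End(B_{\overline K_0})\otimes\Q$ contains a field of degree $2\dim B$, then $B_{\overline K_0}$ is isogenous to an abelian variety defined over $\overline{\mathbb F}_p$. This is due to Grothendieck, see \cite{Oo73}.
\end{enumerate}

\begin{theorem}\label{th_main}
Let $g\geq3$. Over an algebraically closed field of characteristic $p$, every complete ordinary subvariety of $\Ac_g$ has dimension strictly less than $g(g-1)/2$.
\end{theorem}
\begin{proof}
Suppose not. By adding a level structure, spreading out and specializing, we get a complete ordinary subvariety $Z\subset\Sh$ over $k=\overline{\mathbb F}_p$ of dimension at least $d$. Its dimension is $d$ by proposition \ref{p_known}(3). We choose $Z$, $x$ and $u$ as in theorem \ref{th_lin}. Let $K_0$ be the function field of a form of $Z$ over a finite field, so that $K_0^{\mathrm{sep}}=K^{\mathrm{sep}}$.

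Over $R$, the fibre of $A[p^n]\to\Lambda/p^n\Lambda$ above the class of $a\in\Lambda$ is the Kummer torsor of $p^n$-th roots of the values $q(ab)$, where $b$ runs over a basis of $\Lambda$. It has a point over $L^{\mathrm{sep}}$ if and only if these values are $p^n$-th powers in $L$. By lemma \ref{l_coord} and theorem \ref{th_lin}, this means that $a\in\Z_pu+p^n\Lambda$. The extension $L/K$ is separable, so $\overline K\cap L^{\mathrm{sep}}=K^{\mathrm{sep}}$. We obtain
\[
A(K_0^{\mathrm{sep}})[p^\infty]=(\Q_p/\Z_p)\,u.
\]
This Galois module defines an \'etale $p$-divisible subgroup $\mathcal G\subset A[p^\infty]$ of height one over $K_0$. By (a), the maximal \'etale quotient of $A[p^\infty]$ has a non-zero map to $\mathcal G$. Hence $A[p^\infty]$ has an endomorphism with image $\mathcal G$. By (b), some element of $\End(A_{\overline K})\otimes\Z_p$ has rank one on the Dieudonn\'e module of $A_{\overline K}$.

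Suppose that $A_{\overline K}$ is simple. Then $\End(A_{\overline K})\otimes\Q$ is a division algebra, of dimension $m^2$ over its centre $F$. After extension of scalars it becomes a product of $[F:\Q]$ matrix algebras. Since endomorphisms have rational traces, each simple module occurs in the Dieudonn\'e module with the same multiplicity $2g/(m[F:\Q])$. All ranks are multiples of this number, so $m[F:\Q]=2g$. A maximal subfield then has degree $2g$. By (c) and lemma \ref{l_isog}(2), $Z$ is a point, which is absurd.

So $A_{\overline K}$ is isogenous to a product of principally polarized abelian varieties of dimensions $g_1,g_2\geq1$. Lemma \ref{l_isog} and proposition \ref{p_known}(3) give
\[
d\leq\frac{g_1(g_1-1)}2+\frac{g_2(g_2-1)}2=d-g_1g_2,
\]
a contradiction.
\end{proof}

\end{document}
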